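\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\St}{\overline{H}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\mres}{\mathbin{\llcorner}}

\title{Non-existence and existence of solutions\\ to the (free boundary) sliding Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

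\begin{document}
\maketitle

\begin{abstract}
We show that David's sliding Plateau problem can have no solution, although all its data are smooth. There is a smooth closed surface in $\R^3$, and an embedded disk with boundary on it, whose sliding deformations include no set of least area. We give counterexamples in every dimension $d\geq2$ and every codimension. In the other direction, we solve the problem for continuous deformations in every dimension $d\geq3$ and every codimension, provided that the top cohomology group of the initial set is finite. The proof uses no retraction onto the limit set, and we show that minimal sets need not be Lipschitz neighborhood retracts.
\end{abstract}

\tableofcontents

\section{Definitions and main results}
\subsection{Introduction}
The sliding Plateau problem was proposed by David in \cite{D1} (2012). One starts from a boundary $\Gamma\subset\R^n$ and a compact set $E_0$, and deforms $E_0$ in such a way that its points on $\Gamma$ remain on $\Gamma$. The question is whether one of the deformed sets has the least $\HH^d$ measure. Unlike in the problem of Reifenberg \cite{Rei} (1960), there is no homology theory or coefficient group to choose, and the solution comes with a parametrization.

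In \cite{DGM} (2014) and \cite{DDG} (2015), De Lellis, Ghiraldin, Maggi, De Philippis and De Rosa prove that minimizing sequences converge weakly, away from $\Gamma$, to minimal sets. In \cite{L1} and \cite{L2} (2020), Labourie carries this convergence up to the boundary, so that the measure of $E\cap\Gamma$ can be counted. He also proves that the Reifenberg condition passes to the weak limit, which solves the free boundary Reifenberg problem. For the sliding problem, what is missing is a proof that the limit is a deformation of $E_0$, up to a negligible set.

In \cite{D3} (2018), David explains how this would follow from a Lipschitz retraction onto the limit, and raises the question of such retractions in higher dimensions. Fang \cite{Fang} (2016) obtains the relevant regularity for two-dimensional sets in $\R^3$ which contain the whole boundary surface. In \cite{DL} (2025), David and Labourie complete the program for $d=2$, when $\Gamma$ consists of smooth curves which satisfy an accessibility condition. To our knowledge, the literature contains no counterexample with a smooth boundary, and no general existence theorem with $d\geq3$ and $n-d\geq2$. We provide both.

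\subsection{Sliding competitors}
\textbf{Notation} Throughout, $2\leq d<n$ and $\Gamma\subset\R^n$ is compact. \emph{Smooth} means $C^\infty$, and a set is \emph{negligible} if its $\HH^d$ measure is zero. We write $I=[0,1]$. The closed unit ball of $\R^d$ is $\BB^d$ and its boundary is $\Sp^{d-1}$. A \emph{continuum} is a compact connected set.

\begin{defi}[Sliding competitor]
Let $E_0\subset\R^n$ be compact. A \emph{continuous competitor} is a set $f(E_0)$, where $f\colon E_0\to\R^n$ is continuous and $f|_{E_0\cap\Gamma}$ is homotopic to the inclusion through maps into $\Gamma$. It is a \emph{Lipschitz competitor} if $f$ can be taken Lipschitz.
\end{defi}

By the Tietze theorem, the homotopy extends to a homotopy from $\mathrm{id}$ to $f$ on $E_0$. So the Lipschitz competitors are those of David. Our first result answers his problem in the negative.

\begin{main}[Non-existence]\label{A}
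In each of the following cases, there is a smooth closed hypersurface $\Gamma\subset\R^n$ and a smooth compact $d$-dimensional submanifold $E_0$, with $E_0\cap\Gamma=\partial E_0$, which have the stated property.
\begin{enumerate}
\item[(i)] $d=2$ and $n=3$. The surface $\Gamma$ is connected, $E_0$ is a disk, and $\HH^2$ has no minimizer among Lipschitz competitors, nor among continuous ones.
\item[(ii)] $d\geq3$ and $n=d+1$. The measure $\HH^d$ has no minimizer among Lipschitz competitors.
\item[(iii)] $d\geq3$ and $n=d+2$. The measure $\HH^d$ has no minimizer among Lipschitz competitors, nor among continuous ones.
\end{enumerate}
\end{main}

These data remain without solution in any larger Euclidean space, since the orthogonal projection of a minimizer would be a minimizer. Hence David's problem has smooth counterexamples for all $2\leq d<n$.

In each example, one part of $E_0$ is forced to become an explicit film, and $\Gamma$ touches this film along a compact set $W$ of our choice. A second part of $E_0$ can lie on the film at almost no cost, with its boundary close to $W$. In a minimizer it would have to do so at no cost, and we choose $W$ to make this impossible. The reason is topological in (i), metric in (ii) and arithmetic in (iii). In (iii), the set $W$ encodes a linear system over $\Z$ which has no solution, although each finite subsystem has one.

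No such system exists over a finite group, and this leads to our second result. See Theorems \ref{sol1} and \ref{sol2} for general energies and for arbitrary compact boundaries.

\begin{main}[Existence]\label{B}
Let $d\geq3$ and let $\Gamma\subset\R^n$ be a smooth closed submanifold of any dimension. Assume that $(E_0,E_0\cap\Gamma)$ is homeomorphic to a finite simplicial pair $(K,A)$ with $\dim K\leq d$ and $\dim A\leq d-1$, and that $H^d(K,A;\Z)$ is finite. Then $\HH^d$ has a minimizer among continuous competitors.
\end{main}

This applies to every compact, connected, non-orientable smooth $d$-manifold $E_0$ with $E_0\cap\Gamma=\partial E_0$. By Theorem \ref{A}(iii), the finiteness assumption cannot be removed.

\begin{rmk*}
The counterexamples have $\dim\Gamma\geq d$, and they rely on the fact that the whole of $\HH^d(E)$ is counted. We do not decide the problem for an orientable $E_0$ and a boundary of dimension $d-1$. We also do not claim that the minimizer of Theorem \ref{B} is a Lipschitz competitor.
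\end{rmk*}

The idea that, for $d\geq3$, negligible sets and the Hurewicz theorem turn homotopy into homology is due to White \cite{White}. The main step towards Theorem \ref{B} is a version of it for arbitrary compact sets (Lemma \ref{completion}).

\subsection{Minimal sets and retractions}
We use one regularity theorem, due to David \cite[Section 5]{D2}. Let $\Gamma$ be a smooth closed submanifold and $S$ a compact set with $\HH^d(S)<\infty$. If no Lipschitz sliding deformation of $S$ has smaller measure, then $S$ is $d$-rectifiable. Both classes of competitors are stable under these deformations, so \emph{a minimizer in either class is rectifiable}.

The next proposition shows that the retraction method is not available in general. The projection argument follows Morgan \cite{Morgan}, and the obstruction is a fast loop as in \cite{BF}.

\begin{prop}
The six-dimensional set
\[
V=\{z\in\C^4 \mid z_1z_2+(z_1+z_2)z_3z_4=0\}
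\]
is minimal in the sense of Almgren. There is no Lipschitz map $r\colon U\to V$, defined on a neighborhood $U$ of $0$, such that $r=\mathrm{id}$ on $V\cap U$.
\end{prop}
\begin{proof}
Let $p_i\colon\C^4\to\C^3$ forget $z_i$. Consider a real $6$-plane with orthonormal normal vectors $v,w$. The Jacobian of $p_i$ on it is $|\mathrm{Im}(\overline{v_i}w_i)|$. These four numbers add up to at most $1$, with equality on complex planes. The equation of $V$ has degree one in each variable, so almost every fiber of $p_i$ meets $V$ exactly once.

Let $B$ be an open ball, and let $\varphi\colon B\to B$ be Lipschitz and equal to $\mathrm{id}$ near $\partial B$. The images of the current $V\cap B$ by $p_i$ and by $p_i\circ\varphi$ have top dimension and the same boundary, so they are equal. Thus $p_i\varphi(V\cap B)$ contains almost all of $p_i(V\cap B)$, and
\[
\HH^6(\varphi(V\cap B))\geq\sum_i\HH^6(p_i(V\cap B))=\HH^6(V\cap B).
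\]

With $u_j=z_j+z_3z_4$, the equation of $V$ reads $u_1u_2=(z_3z_4)^2$. For small $t>0$, the loop $z_3=z_4=t$, $u_1=\overline{u_2}=t^2e^{i\theta}$ lies in $V$ and bounds a disk of diameter $O(t^2)$ in $\C^4$. A Lipschitz retraction would contract the loop in a subset of $V$ of diameter $O(t^2)$. On that subset $z_3z_4\neq0$, so $u_1\neq0$. But $u_1$ winds once along the loop.
\end{proof}

\section{Operations on sliding competitors}
\subsection{Slices and loops}
\textbf{Notation} A point of $\R^{d+1}$ is written $(x,y)\in\R^d\times\R$, and $p(x,y)=x$. We identify $\R^d$ with the plane $P=\{y=0\}$. Its open unit ball is $D$, of measure $|D|$.

We first recall the continuation principle of Leray and Schauder.

\begin{lem}\label{continuation}
Let $M,M'$ be oriented manifolds without boundary, of the same dimension. Let $g$ be a continuous map from an open subset of $I\times M$ to $M'$, and let $Z=g^{-1}(q)$. Assume that $Z_0=Z\cap(\{0\}\times M)$ is compact and that $g(0,\cdot)$ has non-zero degree at $q$. Then some component of $Z$ meets $Z_0$, and is non-compact or meets $\{1\}\times M$.
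\end{lem}
\begin{proof}
Otherwise, each component which meets $Z_0$ has a compact and relatively open neighborhood in $Z$ which misses $\{1\}\times M$. Finitely many of these cover $Z_0$. The degree is then zero, by homotopy invariance near their union.
\end{proof}

\begin{lem}\label{flat}
Let $S\subset\R^{d+1}$ be compact and rectifiable, with $\HH^d(S)\leq|D|$. Let $U\subset\R^d$ be open and $f\colon U\to S$ continuous. Assume that $p\circ f$ is a proper map from $U$ to $D$ of non-zero degree. Then, for some $y_0$, the set $S$ is the union of $\overline D\times\{y_0\}$ and a negligible set.
\end{lem}
\begin{proof}
Let $\gamma\colon I\to D$ be a segment. Lemma \ref{continuation}, applied to $pf(z)-\gamma(t)$, gives a continuum in $S$ whose projection is $\gamma(I)$. Taking Hausdorff limits, every closed chord of $D$ is the projection of a continuum in $S$.

Fix a coordinate direction of $\R^d$. By the coarea formula, the integral of $\HH^1(S\cap p^{-1}(L))$ over the chords $L$ in this direction is at most $\HH^d(S)\leq|D|$. So for almost every $L$, the slice has the same length as $L$. It is then the union of a horizontal segment over $L$ and a set of zero length.

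It follows that, over almost every $x\in D$, the set $S$ has a single point $(x,y(x))$, and that $y$ is essentially constant on almost every chord in each coordinate direction. So $y$ is essentially equal to a constant $y_0$. As $S$ is closed, it contains $\overline D\times\{y_0\}$, which accounts for all its measure.
\end{proof}

The next lemma is specific to $d=2$. It says that a negligible set cannot help a contractible loop to turn around a point.

\begin{lem}\label{loops}
Let $S\subset\R^3$ be compact, with $\HH^2(S\setminus P)=0$. Let $c$ be a loop which is contractible in $S$. Assume that $p\circ c$ avoids two points $x_0,x_1$ and has different winding numbers around them. Then some loop contained in $P\cap c(\Sp^1)$ has different winding numbers around $x_0$ and $x_1$.
\end{lem}
\begin{proof}
Take a cubical grid of mesh $\delta$ in which $P$ is a subcomplex, and whose edges miss the vertical lines through $x_0$ and $x_1$. Let $X$ be the union of $P$ and all the edges. The map $(x,y)\mapsto(x,\mathrm{sign}(y)(|y|-\delta)_+)$ sends $S$ into the union of $P$ and a negligible compact set. We follow it by radial projections in the cubes, and then in the squares not contained in $P$. This gives a continuous map $g\colon S\to X$ with $|g-\mathrm{id}|\leq C\delta$.

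The loop $g\circ c$ is contractible in $X$, so it lifts to a loop $\tilde c$ in the universal cover $\tilde X$. This cover consists of edges and copies of $P$, and it becomes a tree when each copy is collapsed to a point. For each copy $P'$, there is thus a retraction $\tilde X\to P'$ which sends every component of $\tilde X\setminus P'$ to its unique attaching point. Let $c_{P'}$ be the image of $\tilde c$, regarded as a loop in $P$. We consider only the finitely many copies met by $\tilde c$. Then $c_{P'}(\Sp^1)\subset gc(\Sp^1)$ and, for every arc $J\subset\Sp^1$,
\begin{equation}\label{osc}
c_{P'}(J)\ \text{is a point or is contained in}\ gc(J).
\end{equation}

Remove from $\tilde X$ all the lifts of $x_i\in P$. The first homology group of what remains is the direct sum of those of the punctured planes, and the retractions give the components. So the winding number of $pgc$ around $x_i$ is the sum of those of the loops $c_{P'}$. For small $\delta$, one of these loops therefore has different winding numbers around $x_0$ and $x_1$. Call it $c_\delta$.

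By (\ref{osc}), the modulus of continuity of $c_\delta$ exceeds that of $c$ by at most $2C\delta$. So a subsequence converges uniformly as $\delta\to0$, and the limit is the required loop.
\end{proof}

\subsection{Adding a negligible set}
\textbf{Notation} In this subsection $d\geq3$. We write $H_k$ for singular homology and $\St_k$ for Steenrod homology, for which we refer to \cite{Massey}. The latter is an exact homology theory on compact metric pairs $(Q,Z)$. It depends only on $Q\setminus Z$, it has Mayer--Vietoris sequences for closed covers, and it is computed by infinite cellular chains when $Q\setminus Z$ is a locally finite union of open cells. The natural map $\kappa\colon H_k\to\St_k$ is an isomorphism on finite complexes.

Let $Q$ be a compact connected polyhedron and $E\subset Q$ a compact set. A \emph{Whitney complex} of $Q\setminus E$ is a locally finite complex $\WW$ of convex cells, with union $Q\setminus E$, in which only finitely many cells have diameter larger than any given $\varepsilon>0$. Let $C_k(G)$ be the group of all chains, finite or not, on the $k$-cells of $\WW$ with coefficients in $G$. Let $Z$ be the union of $E$ and the cells of dimension $\leq d-1$. Then $Z$ is compact, $Z\setminus E$ is negligible, and
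\begin{equation}\label{coker}
\St_d(Q,Z;G)=C_d(G)/\partial C_{d+1}(G).
\end{equation}
When $Q$ is contractible, this group is also $\St_{d-1}(Z;G)$.

The second part of the next lemma is an elementary case of the representation of Steenrod classes by spheres; see \cite{Mel} for general results.

\begin{lem}\label{whitney}
\begin{enumerate}
\item[(a)] Every continuous map from a compact polyhedron of dimension $\leq d-1$ to $Q$ is homotopic to a map into $Z$. The homotopy fixes the values which lie in $Z$, and keeps every other value in the smallest closed cell containing it.
\item[(b)] Every element of $\St_d(Q,Z;\Z)$ is represented by a continuous map $(\BB^d,\Sp^{d-1})\to(Q,Z)$.
\end{enumerate}
In particular, if $Q$ is contractible, then $Z$ is $(d-2)$-connected and the map $\kappa\colon H_{d-1}(Z;\Z)\to\St_{d-1}(Z;\Z)$ is surjective.
\end{lem}
\begin{proof}
(a) We treat the cells of dimension $\geq d$ by decreasing dimension. In each open cell, we perturb the map so that it misses a point, and we project radially from that point. The result is continuous on the preimage of $E$, because the cells near $E$ are small.

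(b) Applying (a) to paths, we see that $Z$ is connected and locally connected. By the Hahn--Mazurkiewicz theorem, there is a surjective path $\gamma\colon I\to Z$. Let $\sum_i m_iF_i\in C_d(\Z)$. After inserting pauses in $\gamma$, there are disjoint open intervals $J_i$ such that $\gamma(J_i)$ is a point of $\partial F_i$. Compose $\gamma$ with an affine function from $\BB^d$ onto $I$.

In the slab over $J_i$, choose a small half-ball centered on $\Sp^{d-1}$. On it, replace the constant map by a map of degree $m_i$ into $F_i$, which sends the boundary of the half-ball to $\partial F_i$ and is unchanged on the inner hemisphere. The new map is continuous, since $\mathrm{diam}\,F_i\to0$. It has degree $m_i$ over $F_i$, and all its other values lie in $Z$.
\end{proof}

Our main lemma states that $\kappa$ is also injective, for a suitable complex.

\begin{lem}\label{completion}
Let $d\geq3$ and let $E\subset\R^n$ be compact and non-empty. There is a compact $(d-2)$-connected set $Y\supset E$ such that $Y\setminus E$ is negligible and
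\[
\kappa\colon H_{d-1}(Y;G)\to\St_{d-1}(Y;G)
\]
is an isomorphism for every finitely generated abelian group $G$.
\end{lem}
\begin{proof}
We may assume $E\subset Q_0=[0,1]^n$. Starting from $Q_0$, we subdivide a dyadic cube of side $s$ whenever its distance to $E$ is at most $10\sqrt n\,s$. The cubes which are never subdivided define a Whitney complex of $Q_0\setminus E$, where a face is subdivided as soon as an adjacent cube of its size is. Let $Y$ be the union of $E$ and the $(d-1)$-skeleton.

By Lemma \ref{whitney}, $Y$ is $(d-2)$-connected, so $H_{d-1}(Y;G)=H_{d-1}(Y;\Z)\otimes G$. Formula (\ref{coker}) also commutes with tensoring by a finitely generated group. It is therefore enough to prove that $\kappa$ is injective for $G=\Z$.

\emph{Step 1. We split boxes.} A \emph{box} is a product $Q\subset Q_0$ of intervals such that, for some $j$, all the endpoints are in $2^{-j}\Z$ and all the lengths are $2$, $3$ or $4$ times $2^{-j}$. Increasing $j$ by one if necessary, we can find a side of length at least $3\cdot2^{-j}$. Let $Q'$ and $Q''$ be the boxes obtained by removing a length $2^{-j}$ from one end or the other of this side. Their relative interiors cover $Q$. The diameters tend to zero under repeated splitting.

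Assume that $Q$ meets $E$. Then all the dyadic cubes of side $2^{-j}$ in $Q$ have been subdivided. So each of $Q$, $Q'$, $Q''$ and $Q'\cap Q''$ is a union of cells outside $E$, and Lemma \ref{whitney} applies to it.

\emph{Step 2. We split spheres.} Let $Q$ meet $E$, and let $\sigma\in H_{d-1}(Y\cap Q)$ satisfy $\kappa\sigma=0$. The set $Y\cap Q'\cap Q''$ is $(d-2)$-connected. So the singular Mayer--Vietoris sequence gives
\[
\sigma=\sigma'+\sigma'',\qquad \sigma'\in H_{d-1}(Y\cap Q'),\quad\sigma''\in H_{d-1}(Y\cap Q'').
\]
By the Steenrod Mayer--Vietoris sequence, $(\kappa\sigma',\kappa\sigma'')$ is the image of $(z,-z)$ for some $z\in\St_{d-1}(Y\cap Q'\cap Q'')$. Lemma \ref{whitney} gives $z=\kappa\tau$. We replace $\sigma'$ by $\sigma'-\tau$ and $\sigma''$ by $\sigma''+\tau$. Then $\kappa\sigma'=0$ in $Y\cap Q'$, and $\kappa\sigma''=0$ in $Y\cap Q''$.

As $d-1\geq2$, the Hurewicz theorem identifies these singular homology groups with homotopy groups. Thus any map $\Sp^{d-1}\to Y\cap Q$ which represents $\sigma$ extends, with values in $Y\cap Q$, to $\BB^d$ minus two small disjoint interior balls. The two new boundary spheres are mapped into $Y\cap Q'$ and $Y\cap Q''$, where they represent $\sigma'$ and $\sigma''$.

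\emph{Step 3. We iterate.} Start from a map $\Sp^{d-1}\to Y$ in the kernel of $\kappa$. Apply Step 2 in $Q_0$, then in each of the two holes, and so on, the radii of the holes being at least halved each time. When the box $Q$ of a hole misses $E$, the set $Y\cap Q$ is a finite complex. Then $\kappa$ is injective there, and we fill the hole inside $Y\cap Q$.

Every remaining point of $\BB^d$ is the intersection of a nested sequence of holes. We send it to the intersection of the corresponding boxes, which is a point of $E$. Each hole is mapped into its box, so the map is continuous at these points too. We have extended the sphere to a map $\BB^d\to Y$.
\end{proof}

\section{Plateau problems without solution}
\subsection{Boundaries with a prescribed contact set}
Let $W\subset\R^m$ be compact and let $O\supset W$ be a smooth bounded open set. Every closed set is the zero set of a smooth non-negative function. So there is a smooth $h\geq0$ on $\R^m$ such that $\{h=0\}=W$, $\{h<1\}=O$, and $\{h=1\}=\partial O$ is a regular level. We set
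\[
\Omega(W,O)=\{(x,y)\in\R^m\times\R\mid (y-1)^2+h(x)\leq1\}.
\]
Its boundary is a smooth closed hypersurface which meets $\{y=0\}$ exactly along $W$. It contains the graph over $\overline O$ of $\eta=1-\sqrt{1-h}$, which we call the \emph{lower sheet}. We have
\begin{equation}\label{height}
0\leq\eta\leq h\leq C\,\dist(\cdot,W)^2\quad\text{on }\overline O.
\end{equation}

For cases (i) and (ii), we take $m=d$ and $O=\{1/4<|x|<3/4\}$, and we consider the disjoint solid tori
\[
\Omega_1=\{(|x|-2)^2+y^2\leq1\},\qquad\Omega_2=\Omega(W,O).
\]
The first one meets the cylinder $\overline D\times\R$ only along $\partial D\times\{0\}$. The balls
\[
D_1=\{|x|\leq1,\ y=|x|^2-1\},\qquad D_2=\{|x|\leq1/4,\ y=1\}
\]
are disjoint, and $D_i$ meets $\Omega_1\cup\Omega_2$ exactly along $\partial D_i\subset\partial\Omega_i$.

\subsection{A disk in three-space}
\begin{proof}[Proof of Theorem \ref{A}(i)]
\emph{Step 1. We define the data.} Let $W\subset\R^2=\C$ be the Warsaw circle
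\[
W=\Big[\frac25,\frac35\Big]\cup\Big\{\Big(\frac12+\frac1{10}\sin\frac{2\pi^2}{\theta}\Big)e^{i\theta}\ \Big|\ 0<\theta\leq2\pi\Big\}.
\]
A loop in $W$ runs through only finitely many oscillations. So it lies in a finite tree and is contractible in $W$.

We join $\Omega_1$ to $\Omega_2$ by the following arc. It goes straight from $(3,0,0)$ to $(5,0,0)$. It then rises to height $3$, while its projection runs once around the circle of center $(8,0)$ and radius $3$. It goes straight back to $(1/2,0,3)$, and descends to the point $(1/2,0,2)$ of $\Omega_2$. We add a thin tube around this arc to $\Omega_1\cup\Omega_2$ and smooth the corners. The boundary $\Gamma$ of the resulting solid is a smooth connected surface of genus two.

Let $b$ be an arc in $\Gamma$ from $\partial D_1$ to $\partial D_2$, whose interior misses both circles. We obtain the disk $E_0$ by joining $D_1$ and $D_2$ with a thin band, outside the solid, along $b$. With suitable orientations, its boundary is homotopic in $\Gamma$ to
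\begin{equation}\label{word}
\partial D_1\cdot b\cdot\partial D_2\cdot b^{-1}.
\end{equation}

\emph{Step 2. The infimum is at most $|D|$.} Let $w_k$ be the loop made of the part $\theta\geq2\pi/k$ of $W$ and the circular arc $\{\frac12e^{i\theta}\mid0\leq\theta\leq2\pi/k\}$. Its lift to the lower sheet is homotopic to $\partial D_2$ in $\Gamma$, up to orientation. This lift bounds a Lipschitz disk contained in the union of $\overline D$ and the wall $\{0\leq y\leq\eta(x)\}$ over $w_k$. As $\eta=0$ on $W$, the wall has area at most $\pi/k$.

We map $D_2$ to this disk, $D_1$ to $\overline D$, and the band to a Lipschitz path in $\Gamma$, chosen so as to preserve the class (\ref{word}). This is a Lipschitz competitor of area at most $|D|+\pi/k$.

\emph{Step 3. A minimizer is flat.} Suppose that $S=f(E_0)$ is a minimizer in either class. It is rectifiable and $\HH^2(S)\leq|D|$. So $p(S)$ misses a point $x'$ of the disk of center $(8,0)$ and radius $2$.

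Let $R\cong\R^2$ be the universal cover of $\R^2\setminus\{x'\}$. No loop of the solid winds around $x'$, so $p|_\Gamma$ lifts to a map $\tilde p\colon\Gamma\to R$. Let $\tilde D\subset R$ be the copy of $D$ bounded by $\tilde p(\partial D_1)$. The tube turns once around $x'$ before it enters $D\times\R$. Hence $\tilde p$ sends $\Gamma\cap(D\times\R)$ to another copy of $D$, and $\tilde p(\Gamma)$ misses $\tilde D$.

The image of the loop (\ref{word}) by $\tilde p$ winds once around $\tilde D$. The same is then true of $\tilde p\circ f|_{\partial E_0}$. As $E_0$ is a disk, this loop extends to a lift of $p\circ f$ on $E_0$. Let $U$ be the preimage of $\tilde D$. It lies in the interior of $E_0$, and $p\circ f\colon U\to D$ is proper of degree $\pm1$. By Lemma \ref{flat}, $S$ is the union of $\overline D\times\{y_0\}$ and a negligible set.

If $y_0\neq0$, some point of $\partial D\times\{y_0\}$ is not on $\Gamma$. An isotopy supported near this point can push the edge of the disk inwards, which decreases the area. So $y_0=0$.

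\emph{Step 4. We conclude.} The vertical lines through $x_0=0$ and $x_1=(-7/8,0)$ miss $\Gamma$. The winding numbers of the projection of (\ref{word}) around these points differ by one, and the same holds for $f|_{\partial E_0}$. Lemma \ref{loops} gives a loop in $\Gamma\cap P$ with different winding numbers around $x_0$ and $x_1$.

However, $\Gamma\cap P\subset W\cup(P\setminus D)$. A loop in $W$ is contractible in $W$, and a loop in $P\setminus D$ winds equally around all points of $D$. This is a contradiction.
\end{proof}

\subsection{Lipschitz competitors in codimension one}
\begin{proof}[Proof of Theorem \ref{A}(ii)]
Let $\psi\colon\Sp^{d-1}\to[2/5,3/5]$ be $\frac12$-H\"older and not of bounded variation. Then $V=\{r\theta\mid0\leq r<\psi(\theta)\}$ has infinite perimeter. We take
\[
W=\partial V,\qquad\Gamma=\partial\Omega_1\cup\partial\Omega_2,\qquad E_0=D_1\cup D_2.
\]

Mollifying $\psi$ at scale $\varepsilon$ gives a smooth sphere $W_\varepsilon$ within distance $C\varepsilon^{1/2}$ of $W$, with $\HH^{d-1}(W_\varepsilon)\leq C\varepsilon^{-1/2}$. By (\ref{height}), the wall $\{0\leq y\leq\eta(x)\}$ over $W_\varepsilon$ has measure at most $C\varepsilon^{1/2}$. Its union with $\overline D$ is a Lipschitz competitor, so the infimum is at most $|D|$.

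Suppose that $S=f(E_0)$ is a minimizer, with $f$ Lipschitz. Lemma \ref{flat} applies to the restriction of $f$ to $D_1\cap(pf)^{-1}(D)$. As in Step 3 above, $S$ is the union of $\overline D\times\{0\}$ and a negligible set. The integral current $T=f_\#D_2$ is therefore supported in $P$, and $\partial T$ is supported in $P\cap\partial\Omega_2=W$. By the constancy theorem, $T$ is a multiple of the current of integration over $V$. The factor is the degree of $pf|_{D_2}$ at $0$, which is $\pm1$. Since $\partial T$ has finite mass, $V$ has finite perimeter, a contradiction.
\end{proof}

\subsection{Continuous competitors in codimension two}
We use a rank two group of a kind that goes back to Pontryagin. Let $\Pi\subset\mathbf{Q}^2$ be generated by $g_0=(2,0)$ and the elements $k_j=(-1,3^{-j})$, $j\geq0$. Consider integer unknowns $a_g,b_g,c_g$, indexed by $g\in\Pi$, and the equations
\begin{equation}\label{system}
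a_g+b_{g'}+c_{-g-g'}=0\qquad(g,g'\in\Pi).
\end{equation}

\begin{lem}\label{arith}
Every finite part of (\ref{system}) has a solution with $a_{g_0}-a_0=1$. The whole system has no solution with $a_{g_0}-a_0=\pm1$.
\end{lem}
\begin{proof}
We have $k_j=3k_{j+1}+g_0$. So every finite subset of $\Pi$ lies, for some $j$, in the free abelian group with basis $(g_0,k_j)$. Take a morphism $\varphi$ from this group to $\Z$ with $\varphi(g_0)=1$, and set $a_g=b_g=c_g=\varphi(g)$.

A solution of the whole system satisfies $a_g+b_{g'}=a_{g+g'}+b_0$. It follows that $\varphi(g)=a_g-a_0$ is a morphism $\Pi\to\Z$. As $2k_0+g_0=3^j(2k_j+g_0)$ for all $j$, we get $2\varphi(k_0)+\varphi(g_0)=0$. So $\varphi(g_0)$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(iii)]
A point of $\R^{d+2}$ is written $(x,y)$, with $x=(\xi,s)\in\R^d\times\R$.

\emph{Step 1. We force a film with a triple junction.} Equip the half-space $M=\{(\rho,s,y)\mid\rho>0\}$ with the length element $\rho^{d-1}$ times the Euclidean one. The \emph{rotation} of a subset of $M$ is its preimage by $(\xi,s,y)\mapsto(|\xi|,s,y)$.

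Let $N$ consist of three geodesic arcs of length $r$, which leave $o=(1,0,0)$ at angles of $120^\circ$ in the totally geodesic plane $y=0$. Extend each arc by $r/10$ to a point $o_i$, and let $\beta_i$ be the closed geodesic ball of center $o_i$ and radius $r/10$. The point $o$ is critical for $\sum_i\dist(\cdot,o_i)$. After rescaling, this function tends as $r\to0$ to its Euclidean analogue, which has a unique and non-degenerate minimum. So we can fix $r$ small enough that $o$ is its only minimum, that $\dist(\beta_i,\beta_j)>r$ for $i\neq j$, and that the balls are at distance more than $3r$ from $\{\rho=0\}$.

A continuum of finite length which meets the three balls contains a possibly degenerate tripod joining them. So its length is at least $3r$, with equality only if it contains $N$.

Let $E\subset\{y=0\}$ be the rotation of $N$ and let $\Gamma_i$ be the rotation of $\partial\beta_i$. For $i<j$, let $C_{ij}$ be the rotation of the shortest arc from $\beta_i$ to $\beta_j$. These three disjoint cylinders can be slid onto $E$ by a Lipschitz map. We make the following claim.

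\medskip
\noindent\emph{Let $S$ be a compact rectifiable set with $\HH^d(S)\leq\HH^d(E)$, which contains a continuous sliding deformation of each $C_{ij}$. Then $S$ is the union of $E$ and a negligible set.}
\medskip

For $\theta\in\Sp^{d-1}$, let $S_\theta=\{(\rho,s,y)\in\overline M\mid(\rho\theta,s,y)\in S\}$. Apply Lemma \ref{continuation} to the map $\xi/|\xi|$ on the deformed cylinder $C_{ij}$. We get a continuum in $S_\theta$ which joins $\beta_i$ to $\beta_j$ or to $\{\rho=0\}$. If one of the three continua reaches $\{\rho=0\}$, or if they are pairwise disjoint, then $S_\theta$ has length more than $3r$. Otherwise, the union of two of them is a continuum which meets the three balls.

So $S_\theta$ has length at least $3r$, and it contains $N$ in case of equality. The coarea formula gives
\[
\HH^d(S)\geq\int_{\Sp^{d-1}}\int_{S_\theta}\rho^{d-1}\,\mathrm{d}\HH^1\,\mathrm{d}\theta\geq3r\,\HH^{d-1}(\Sp^{d-1})=\HH^d(E).
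\]
Thus $N\subset S_\theta$ for almost every $\theta$, and the claim follows because $S$ is closed.

\emph{Step 2. We draw the system (\ref{system}) on the film.} Near a point of the junction, take a bilipschitz chart of $\R^{d+1}$, defined on a cube $Q$, in which $E$ is a union of three coordinate half-hyperplanes with a common edge. We call them the \emph{sheets}, and we orient them so that they induce the same orientation on the edge. Let $B\subset Q$ be a small Euclidean ball around the point, and let $Q'\subset B$ be a smaller closed cube of the chart. Each sheet has coordinates $(t,u,v)\in\R\times\R^{d-2}\times[0,\infty[$, which we scale so that $Q'$ has half-side $2$.

To each equation $e$ of (\ref{system}), we assign an open ball $B_e$ of the chart, centered on the $t$-axis. We take these balls with disjoint closures, inside the ball of radius $1/4$. We assign the unknowns $a_g$, $b_g$, $c_g$ to the first, second and third sheet respectively. Since $d\geq3$, the unknowns $\alpha$ of a given sheet can be given disjoint, connected, open cones $\Sigma_\alpha\subset\{(u,v)\mid v>0\}$.

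We define a subset $V_\alpha$ of the sheet of $\alpha$. It is the union of the half-balls $B_e\cap\{v>0\}$, for the equations $e$ which involve $\alpha$, and of the set
\[
\{|t|<1,\ (u,v)\in\Sigma_\alpha,\ |(u,v)|<1\}\setminus\bigcup\{\overline{B_e}\mid e\text{ does not involve }\alpha\}.
\]
The sets $V_\alpha$ are open in $E$ and pairwise disjoint. Each is connected, as one sees by moving radially in $(u,v)$. In $B_e$, the three sheets belong to the three unknowns of $e$. We set
\[
V=\bigcup_\alpha V_\alpha\cup\bigcup_e(B_e\cap E),\qquad W=(E\cap Q')\setminus V.
\]

Let $\ell\subset B$ be a smooth simple closed curve which meets $E$ at only two points, one in $V_{a_{g_0}}$ and one in $V_{a_0}$, transversally and in opposite directions. Let $O$ be the complement in $B$ of a closed tube around $\ell$, thin enough that $W\subset O$. The linking number with $\ell$ identifies $H_{d-1}(O;\Z)$ with $\Z$. Let $\Delta$ be a $d$-dimensional cross-section of the tube, translated to the height $y=1$. Our data are
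\[
\Gamma_4=\partial\Omega(W,O),\qquad\Gamma=\Gamma_1\cup\dots\cup\Gamma_4,\qquad E_0=C_{12}\cup C_{13}\cup C_{23}\cup\Delta.
\]
If $B$ is small, both unions are disjoint and $E_0\cap\Gamma=\partial E_0$. We have $E\cap\Gamma_4=W$.

\emph{Step 3. The infimum is at most $\HH^d(E)$.} Divide $Q$ into cubes of side $\varepsilon$, with $E\cap Q$ as a subcomplex. Only finitely many unknowns and equations are involved in the closed $d$-cells contained in $V$. We give these cells the multiplicities provided by Lemma \ref{arith}, and we obtain a cellular chain $T$.

A $(d-1)$-cell does not appear in $\partial T$ if all the adjacent $d$-cells of $E$ lie in $V$. So the support $|\partial T|$ is within distance $C\varepsilon$ of $W$. It has at most $C\varepsilon^{-d}$ cells, whence $\HH^{d-1}(|\partial T|)\leq C/\varepsilon$. By (\ref{height}), the wall $\{0\leq y\leq\eta(x)\}$ over $|\partial T|$ has measure at most $C\varepsilon$.

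For small $\varepsilon$ and a suitable orientation, the cycle $\partial T$ has linking number $a_{g_0}-a_0=1$ with $\ell$. So $\partial T=\sigma_0+\partial c$. Here $\sigma_0$ is a cellular sphere, homotopic in $\overline O$ to the projection of $\partial\Delta$, and $c$ is a cellular $d$-chain. Both can be taken in a connected subcomplex contained in $O$. By dragging $\sigma_0$ along edges and across the cells of $c$, we obtain a homotopic cellular sphere $\sigma$ whose chain is exactly $\partial T$.

Let $X\subset Q\times I$ be the union of the $(d-1)$-skeleton of $Q\times I$, of $(E\cap Q)\times\{0\}$, and of $|\partial T|\times I$. The complex $X$ is $(d-2)$-connected, and $\sigma\times\{1\}$ is a boundary in $X$. By the Hurewicz theorem and simplicial approximation, this sphere bounds a Lipschitz ball in $X$.

We extend $\eta$ from the subcomplex above to a Lipschitz function on $Q$, and we map the ball by $(x,\tau)\mapsto(x,\tau\eta(x))$. Its boundary now lies on the lower sheet and is homotopic to $\partial\Delta$ in $\Gamma_4$. Its image lies in the union of $E$, the wall and a negligible set. Sliding the cylinders onto $E$, we get a Lipschitz competitor of measure at most $\HH^d(E)+C\varepsilon$.

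\emph{Step 4. A minimizer would solve the system.} Suppose that $S=f(E_0)$ is a minimizer in either class. By Steps 1 and 3, $S\supset E$ and $\HH^d(S\setminus E)=0$. By Szpilrajn's theorem \cite[Chapter VII]{HW}, the locally compact set $S\setminus(E\cup\Gamma_4)$ has topological dimension at most $d-1$. Its \v Cech cohomology with compact supports therefore vanishes in degrees $\geq d$. So, with integer coefficients, the restriction
\[
\check H^d(S,S\cap\Gamma_4)=H^d_c(S\setminus\Gamma_4)\longrightarrow H^d_c(E\setminus W)
\]
is an isomorphism. Composing its inverse with $(f|_\Delta)^*$, we get a morphism
\[
\Phi\colon H^d_c(E\setminus W)\to H^d(\Delta,\partial\Delta)=\Z.
\]

Each $V_\alpha$ is a connected oriented $d$-manifold, open in $E\setminus W$. So it defines a class $[\alpha]\in H^d_c(E\setminus W)$. The classes of the three half-balls of $B_e\cap E$ add up to zero in $H^d_c(B_e\cap E)$. Hence the integers $\Phi[\alpha]$ solve the whole system (\ref{system}).

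Finally, $\Gamma_4$ misses $\ell\times\R$. So the Thom class of $\ell\times\R$ defines a class in $H^d(\R^{d+2},\Gamma_4)$. Its restriction to $(E,W)$ is $\pm([a_{g_0}]-[a_0])$. Its pullback by $f|_\Delta$ is the linking number of $f|_{\partial\Delta}$ with $\ell\times\R$, which is $\pm1$ by the sliding condition. Thus $\Phi[a_{g_0}]-\Phi[a_0]=\pm1$, contrary to Lemma \ref{arith}.
\end{proof}

\section{Existence of sliding solutions}
\subsection{Direct method}
We work with the \emph{admissible energies} $\II$ of \cite[Definition 1.4]{L2}. They are measures comparable to $\HH^d$, and they include $\HH^d$ and the energies of continuous elliptic integrands. We use them only through this comparability and the following result \cite[Proposition 3.1]{L2}, which is proved in \cite{L1}.

\begin{prop}\label{direct}
Let $X\subset\R^n$ be open, with a sliding boundary which is empty or is a smooth closed submanifold of $X$. Let $\II$ be an admissible energy. Consider a class of closed subsets of $X$ which is stable under compactly supported Lipschitz sliding deformations, and on which $\II$ has a finite infimum $m$. Then every minimizing sequence has a subsequence $(E_k)$ such that $\II\mres E_k\rightharpoonup\II\mres E$ in $X$. The set $E$ is the support of the limit measure, and $\II(E)\leq m$.
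\end{prop}

We also recall the obstruction to extending a map. Let $(K,A)$ be a finite simplicial pair with $\dim K\leq d$, and let $G=H^d(K,A;\Z)$. Let $\sigma^*$ denote the cochain dual to a simplex $\sigma$. We set
\[
u=\sum_\sigma[\sigma^*]\,\sigma,\qquad\text{so that}\qquad\partial u=\sum_\tau g_\tau\,\tau.
\]
Here $\sigma$ runs over the $d$-simplexes not in $A$, and $\tau$ over the $(d-1)$-simplexes of $A$. The coefficients $[\sigma^*]$ and $g_\tau$ lie in $G$. The other $(d-1)$-simplexes do not appear, because their coefficients are coboundaries.

If $d\geq3$ and $Y$ is $(d-2)$-connected, then
\begin{equation}\label{obstruction}
a\colon A\to Y\ \text{extends to}\ K\quad\Longleftrightarrow\quad a_*\partial u=0\ \text{in}\ H_{d-1}(Y;G).
\end{equation}
Indeed, the only obstruction lies in $H^d(K,A;\pi_{d-1}Y)=G\otimes H_{d-1}(Y;\Z)$. For any extension of $a$ to the $(d-1)$-skeleton, it equals $\sum_\sigma[\sigma^*]\otimes[a(\partial\sigma)]$, which is $a_*\partial u$.

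\subsection{Applications}
From now on, $d\geq3$ and $(E_0,E_0\cap\Gamma)$ is homeomorphic to a pair $(K,A)$ as above, with $G$ \emph{finite}. We assume that the problem under consideration has a finite infimum $m$, and a minimizing sequence contained in a compact set. For $\II=\HH^d$, the latter condition is obtained by projecting on a ball which contains $\Gamma$. When $\Gamma$ is smooth, the former follows from simplicial approximation. So the next theorem contains Theorem \ref{B}.

\begin{thm}[counting the free part]\label{sol1}
Assume that $\Gamma$ is a smooth closed submanifold and that $\dim A\leq d-1$. Then $\II$ has a minimizer among continuous competitors.
\end{thm}
\begin{proof}
Let $E_k=f_k(K)$ and $E$ be given by Proposition \ref{direct} in $X=\R^n$. Choose a cube $Q$ whose interior contains $\Gamma$, $E$ and all the sets $E_k$. Take a bilipschitz triangulation of $Q$ in which $\Gamma$ is a subcomplex, and refine it to a Whitney complex $\WW$ of $Q\setminus E$. Let $Z$ be the union of $E$ and the $(d-1)$-skeleton of $\WW$.

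We call a map $a\colon A\to Z\cap\Gamma$ \emph{allowed} if it is homotopic in $\Gamma$ to the inclusion. Lemma \ref{whitney}(a) provides an allowed map $a_0$. To every allowed map we associate
\[
o(a)=\kappa(a_*\partial u)\in\St_{d-1}(Z;G)=C_d(G)/\partial C_{d+1}(G).
\]
We are going to find an allowed map with $o(a)=0$.

\emph{Step 1. We describe the effect of sliding.} For each component $\Gamma'$ of $\Gamma$, let $G'\subset G$ be the subgroup generated by the elements $g_\tau$ with $\tau\subset\Gamma'$. Let $\mathcal{E}\subset C_d(G)$ be the group of chains which are supported in $\Gamma$ and have coefficients in $G'$ on each $\Gamma'$. We claim that
\begin{equation}\label{sliding}
\{o(a)-o(a_0)\mid a\ \text{allowed}\}\ \text{is the image of}\ \mathcal{E}.
\end{equation}
A homotopy from $a_0$ to $a$ shows that $a_*\partial u-a_{0*}\partial u$ bounds, in each $\Gamma'$, a chain with coefficients in $G'$. By (\ref{coker}) for the pair $(\Gamma',Z\cap\Gamma')$, this gives one inclusion.

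Conversely, an element of $\mathcal{E}$ can be written $\sum_\tau g_\tau e_\tau$, where $e_\tau$ is an integer chain in the component $\Gamma'$ which contains $\tau$. By Lemma \ref{whitney}(b), $e_\tau$ is represented by a map $(\BB^d,\Sp^{d-1})\to(\Gamma',Z\cap\Gamma')$. We add its boundary sphere to $a_0$ in the interior of $\tau$, using a path in $Z\cap\Gamma'$. These spheres are contractible in $\Gamma$, so the new map is allowed. The value of $o$ has changed by the class of $\sum_\tau g_\tau e_\tau$.

\emph{Step 2. We clear finitely many cells.} Let $\mathcal{F}$ be a finite set of $d$-cells of $\WW$. Let $U$ be the union of the open cells which belong to $\mathcal{F}$ or have a face in $\mathcal{F}$. The set $\overline U$ is compact and misses $E$, so $\HH^d(E_k\cap\overline U)\to0$.

We perform a Federer--Fleming projection of $E_k$ (see \cite[Section 3]{DS}) in the cells of $U$ of dimension $>d$, by decreasing dimension. This multiplies the measure in $\overline U$ by a factor which is bounded independently of $k$. For large $k$, the result covers no open cell of $\mathcal{F}$, and we can also project it out of these cells. All these projections preserve the closed cells, hence $\Gamma$ and the sliding class.

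We then push the image of $A$ into $Z$, by Lemma \ref{whitney}(a). This homotopy avoids $U$. We obtain an allowed map $a$ such that $a_*\partial u$ is a boundary in $Q\setminus U$. Therefore, $o(a)$ has a representative which vanishes on $\mathcal{F}$.

\emph{Step 3. We clear all the cells.} Let $c_0\in C_d(G)$ represent $o(a_0)$. By Step 2 and (\ref{sliding}), the chain $c_0$ agrees, on any finite set of cells, with an element of $\mathcal{E}+\partial C_{d+1}(G)$. Since $G$ is finite, this subgroup is compact in the product topology. So it contains $c_0$. Using (\ref{sliding}) again, we get an allowed map $a$ with $o(a)=0$.

\emph{Step 4. We conclude.} Let $Y\supset Z$ be given by Lemma \ref{completion}, applied to the compact set $Z$. The class $a_*\partial u$ vanishes in $\St_{d-1}(Y;G)$, hence in $H_{d-1}(Y;G)$. By (\ref{obstruction}), $a$ extends to a map $f\colon K\to Y$. The set $f(K)$ is a continuous competitor, and
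\[
\II(f(K))\leq\II(Y)=\II(E)\leq m.\qedhere
\]
\end{proof}

When the part on $\Gamma$ is not counted, the boundary can be arbitrary.

\begin{thm}[not counting the free part]\label{sol2}
Let $\Gamma$ be any non-empty compact set. Then $S\mapsto\II(S\setminus\Gamma)$ has a minimizer among continuous competitors.
\end{thm}
\begin{proof}
Apply Proposition \ref{direct} in $X=\R^n\setminus\Gamma$, and let $E$ be the union of $\Gamma$ and the limit set. Define $Q$, $\WW$ and $Z$ as before, with no condition on the triangulation. The class $o\in\St_{d-1}(Z;G)$ of $\partial u$ is not affected by sliding, because $\Gamma\subset Z$.

By Step 2 above, $o$ has a representative which vanishes on any given finite set of cells. Since $\partial C_{d+1}(G)$ is compact, $o=0$. Step 4 then gives a competitor $S\subset Y$, and $\II(S\setminus\Gamma)\leq\II(E\setminus\Gamma)\leq m$.
\end{proof}

\begin{thebibliography}{99}
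\bibitem{BF} L. Birbrair, A. Fernandes, \emph{Inner metric geometry of complex algebraic surfaces with isolated singularities}, Comm. Pure Appl. Math. 61 (2008).
\bibitem{D1} G. David, \emph{Should we solve Plateau's problem again?}, arXiv:1207.4638.
\bibitem{D2} G. David, \emph{Local regularity properties of almost- and quasiminimal sets with a sliding boundary condition}, Ast\'erisque 411 (2019), arXiv:1401.1179.
\bibitem{D3} G. David, \emph{Sliding almost minimal sets and the Plateau problem}, arXiv:1812.02039.
\bibitem{DL} G. David, C. Labourie, \emph{An existence theorem for sliding minimal sets}, arXiv:2510.01905.
\bibitem{DS} G. David, S. Semmes, \emph{Uniform rectifiability and quasiminimizing sets of arbitrary codimension}, Mem. Amer. Math. Soc. 144 (2000).
\bibitem{DGM} C. De Lellis, F. Ghiraldin, F. Maggi, \emph{A direct approach to Plateau's problem}, J. Eur. Math. Soc. 19 (2017).
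\bibitem{DDG} G. De Philippis, A. De Rosa, F. Ghiraldin, \emph{A direct approach to Plateau's problem in any codimension}, Adv. Math. 288 (2016).
\bibitem{Fang} Y. Fang, \emph{Local $C^{1,\beta}$-regularity at the boundary of two dimensional sliding almost minimal sets in $\R^3$}, arXiv:1611.01343.
\bibitem{HW} W. Hurewicz, H. Wallman, \emph{Dimension theory}, Princeton University Press, 1941.
\bibitem{L1} C. Labourie, \emph{Weak limits of quasiminimizing sequences}, J. Geom. Anal. 31 (2021).
\bibitem{L2} C. Labourie, \emph{Solutions of the (free boundary) Reifenberg Plateau problem}, arXiv:2002.09376.
\bibitem{Massey} W. S. Massey, \emph{Homology and cohomology theory}, Marcel Dekker, 1978.
\bibitem{Mel} S. A. Melikhov, \emph{Steenrod homotopy}, Russian Math. Surveys 64 (2009).
\bibitem{Morgan} F. Morgan, \emph{Calibrations modulo $\nu$}, Adv. Math. 64 (1987).
\bibitem{Rei} E. R. Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. 104 (1960).
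\bibitem{White} B. White, \emph{Existence of least-area mappings of $N$-dimensional domains}, Ann. of Math. 118 (1983).
\end{thebibliography}
\end{document}
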